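# Random clique complexes, one vertex at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Kahle's theorem on the vanishing and nonvanishing of the homology of random clique complexes. Its hardest part, $k$-connectivity, follows from a single recurrence, with a better constant. In a separate section we add vertices one at a time to show that integer homology vanishes through degree $k$ as soon as $np^{k+1}\ge C_k\log n$. This closes the gap in Kahle's theorem and proves his bouquet-of-spheres conjecture.

## 1. Introduction

Let $X=X(n,p)$ be the simplicial complex whose faces are the cliques of the random graph $G(n,p)$. Homology is reduced, with integer coefficients unless others are shown. "W.h.p." means with probability tending to $1$ as $n\to\infty$.

**Theorem 1** (Kahle [10, Theorems 3.4–3.6]). *Fix $k\ge1$ and $\varepsilon>0$.*

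* **(a)** *If $np^{2k+1}-(2k+1)\log n\to\infty$, then w.h.p. $X$ is $k$-connected.*
* **(b)** *If $p\le n^{-1/k-\varepsilon}$, then w.h.p. $H_k(X)=0$.*
* **(c)** *If $np^k\to\infty$ and $np^{k+1}\to0$, then w.h.p. $X$ retracts onto a $k$-sphere.*

*In particular, for $p=n^\alpha$, w.h.p. $H_k(X)=0$ if $\alpha<-1/k$ or $\alpha>-1/(2k+1)$, and w.h.p. $H_k(X)\neq0$ if $-1/k<\alpha<-1/(k+1)$.*

For $k=0$, statement (a) is the Erdős–Rényi connectivity theorem, which [10] quotes.

### Previous work

Most of the work in Theorem 1 is in (a). Kahle applies the nerve theorem inductively to intersections of vertex stars. He then shows that all common neighbourhoods of $2k$ vertices are connected, using large deviation bounds and a count of components in four ranges of sizes. I know of no simpler earlier proof of (a). The deterministic criteria of Meshulam [14] and Barmak (see [5, §6]) need common neighbours for $2k+2$ vertices, so they give only the exponent $1/(2k+2)$.

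Malen [13] strengthened (b) to collapsibility, and Newman [15] studied the window $p=\Theta(n^{-1/k})$. Babson [1] showed that the exponent $1/3$ in (a) is optimal for $k=1$.

Using Garland's spectral method, Kahle [11] showed that *rational* homology in degree $k$ disappears at $np^{k+1}\sim(k/2+1)\log n$. DeMarco, Hamm and Kahn [2] proved the same for $H_1(X;\mathbb F_2)$. Over $\mathbb Z$, the best previous exponent I know is the one in (a). The missing integer statement has been the remaining obstacle to the bouquet-of-spheres conjecture of [10, 11]; see [13, §4] and [3].

### What is new

**A simpler proof of Theorem 1 (Sections 2 and 3).** We start from the star of one vertex and add the other vertices in order. Each is attached along a smaller random clique complex, so the failure probability in (a) satisfies a recurrence in $k$. The proof uses no nerve theorem, concentration inequality or tree counting. It also improves $(2k+1)\log n$ to $(k+2)\log n$.

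The same ordering replaces the chain computations in vertex links in Kahle's proof of (b). The counting in (b) and the octahedron in (c) are his ideas, given here in short, complete form.

**The optimal exponent over $\mathbb Z$ (Section 4).** This section is not needed for Theorem 1. Call a complex *$k$-acyclic* if $H_j=0$ for all $j\le k$.

**Theorem 2.** *For each $k\ge0$ there is a constant $C_k$ such that, if $np^{k+1}\ge C_k\log n$, then w.h.p. $X$ is $k$-acyclic.*

By [11], this is optimal up to the value of $C_k$.

**Corollary 3.** *Fix $k$ and $\varepsilon>0$, and let $C$ be large enough in terms of $k$.*

1. *If $k\ge2$ and $np^{k+1}\ge C\log n$, then w.h.p. $X$ is $k$-connected.*
2. *If $k\ge3$ and $(C\log n/n)^{1/k}\le p\le n^{-1/(k+1)-\varepsilon}$, then w.h.p. $X$ is homotopy equivalent to a nontrivial wedge of $k$-spheres.*

Part 1 proves the connectivity conjecture of [10] for $k\ge2$. Part 2 is the bouquet-of-spheres conjecture. By [1], part 1 fails for $k=1$ and part 2 fails for $k=2$.

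From topology we use only the Mayer–Vietoris, van Kampen and Hurewicz theorems. Corollary 3 also uses the universal coefficient and Whitehead theorems. All are in [7].

## 2. Adding a vertex

Write $Y[S]$ for the subcomplex of $Y$ induced on $S$, and $u\sim v$ for adjacency. Both "$(-1)$-connected" and "$(-1)$-acyclic" mean nonempty. The empty complex has $H_{-1}$ equal to the coefficient group.

Let $v$ be a vertex of a clique complex $Y$, and let $L$ be the subcomplex induced on its neighbours. Then $Y$ is obtained from $Y-v$ by attaching a cone over $L$. With any coefficients, Mayer–Vietoris gives the exact sequence
$$H_k(L)\to H_k(Y-v)\to H_k(Y)\to H_{k-1}(L).\tag{1}$$

Moreover, *if $Y-v$ is $k$-connected and $L$ is $(k-1)$-connected, then $Y$ is $k$-connected.* This is clear for $k=0$. For $k\ge1$, van Kampen's theorem gives $\pi_1(Y)=0$, and then (1) and Hurewicz apply. This step is standard in topological combinatorics; see, for example, [4].

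**Lemma 4.** *Let $Y$ be a clique complex on $[n]=\{1,\dots,n\}$, with $n\ge1$. Let $k\ge0$ and let $R$ be an abelian group. For $2\le v\le n$ put*
$$S_v=\{w\in[n]\setminus\{1,v\}:\ w\sim v\text{ and }(w<v\text{ or }w\sim1)\}.$$

* *(i) If every $Y[S_v]$ is $(k-1)$-connected, then $Y$ is $k$-connected.*
* *(ii) If $H_{k-1}(Y[S_v];R)=0$ for every $v$, then $H_k(Y;R)=0$.*

*Proof.* Vertex $1$ and its neighbours induce a cone, which is contractible. Add the remaining vertices in increasing order. When $v$ is added, its neighbours already present are exactly $S_v$. Apply the two facts above at each step. ∎

We also need one probabilistic fact. Suppose that $S$ is a random subset of an $m$-element set, containing the elements independently, each with probability at least $r$. Factoring the expectation gives
$$\mathbb E\,(1-x)^{|S|}\le(1-rx)^m\qquad(0\le x\le1).\tag{2}$$

## 3. Proof of Theorem 1

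### (a) Connectivity

Fix $p$ and put $\delta=\min(p,\tfrac12)$. Let $q_k(n)$ be the probability that $X(n,p)$ is not $k$-connected. We prove by induction on $k$ that
$$q_k(n)\le4^k(n+1)^{k+2}\,(1-\delta p^{2k})^n\qquad\text{for all }k,n\ge0.\tag{3}$$
This is trivial for $n\le1$, so let $n\ge2$.

*Base $k=0$.* Put $\theta=1-\delta\ge\frac12$ and $x=n\theta^{n/2}$. The right side of (3) is at least $x^2$, so we may assume $x\le1$. A disconnected graph has a nonempty set of $i\le n/2$ vertices that no edge leaves. Hence
$$q_0(n)\le\sum_{1\le i\le n/2}\binom ni\theta^{i(n-i)}\le n\theta^{n-1}+\sum_{i\ge2}\frac{x^i}{i!}\le2n\theta^n+x^2\le(n+1)^2\theta^n.$$

*Step.* For $w\notin\{1,v\}$, the event $w\in S_v$ depends only on the pairs $\{w,1\}$ and $\{w,v\}$. So these $n-2$ events are independent, and each has probability $p$ or $p^2$. They involve no pair inside $[n]\setminus\{1,v\}$, so given $S_v$, the complex $X[S_v]$ is distributed as $X(|S_v|,p)$. By Lemma 4(i), the induction hypothesis and (2),
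$$q_k(n)\le\sum_{v=2}^n\mathbb E\,q_{k-1}(|S_v|)\le n\cdot4^{k-1}(n+1)^{k+1}\,(1-p^2\cdot\delta p^{2k-2})^{n-2}.$$
Since $(1-\delta p^{2k})^{-2}\le4$, this proves (3).

Thus $q_k(n)=O\big(n^{k+2}e^{-n\delta^{2k+1}}\big)$, which tends to $0$ whenever $np^{2k+1}-(k+2)\log n\to\infty$. For $k\ge1$ we have $k+2\le2k+1$, so (a) follows. ∎

### (b) Vanishing for small $p$

We prove slightly more: *w.h.p. $H_j(X;R)=0$ for all $j\ge k$ and all abelian groups $R$.*

First, a clique complex $Y$ with $H_j(Y;R)\ne0$ has at least $2j+2$ vertices. This is trivial for $j=-1$. It follows for larger $j$ by induction from Lemma 4(ii), because each $S_v$ omits at least two vertices.

Fix an integer $t>k+1/\varepsilon$. W.h.p. both of the following hold:

* for $1\le m\le t$, no $m$ vertices span $km$ or more edges;
* no $t$ vertices span $k(t-k)$ or more edges.

Indeed, the expected number of offending sets is $O\big(\sum_{m=1}^t(np^k)^m+n^k(np^k)^{t-k}\big)$, which is $o(1)$ because $np^k\le n^{-k\varepsilon}$.

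Assume both properties, and suppose that $H_j(X;R)\neq0$ for some $j\ge k$. Take a minimal vertex set $W$ with $H_j(X[W];R)\ne0$. By (1), the neighbourhood in $W$ of each vertex of $W$ has nonzero $H_{j-1}(\,\cdot\,;R)$, so it has at least $2j\ge2k$ vertices. Hence $W$ spans at least $k|W|$ edges, and so $|W|>t$.

Take a nonbounding $j$-cycle of $X[W]$ with the fewest faces. It uses every vertex of $W$, by minimality of $W$. Its faces are connected through shared $(j-1)$-faces, since otherwise each component would be a smaller cycle and one of them would be nonbounding.

List the faces so that each after the first shares $j$ vertices with an earlier one. List the vertices in order of first appearance. Every vertex after the first $k$ then has at least $k$ earlier neighbours. So the first $t$ vertices span at least $k(t-k)$ edges, a contradiction. ∎

### (c) A spherical retract

Let $K$ be the graph on the $d=2k+2$ vertices $a_0,b_0,\dots,a_k,b_k$ with all edges except the pairs $a_ib_i$. It is $2k$-regular, and its clique complex is the octahedral $k$-sphere.

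Let $Z$ count the labelled copies of $K$ in $G(n,p)$, so that $\mathbb EZ\sim(np^k)^d$. Two copies sharing $j$ vertices share at most $kj$ edges. Therefore
$$\frac{\operatorname{Var}Z}{(\mathbb EZ)^2}=O\Big(\sum_{j=1}^d(np^k)^{-j}\Big)=o(1),$$
and w.h.p. $Z>\mathbb EZ/2$.

Given that a particular copy is present, its vertices $a_0,\dots,a_k$ have a common neighbour with probability at most $(k+1)p+np^{k+1}=o(1)$. By Markov's inequality, w.h.p. this happens for fewer than $\mathbb EZ/2$ copies. So w.h.p. there is a copy in which $a_0,\dots,a_k$ have no common neighbour. In particular $b_i\not\sim a_i$ for each $i$, so this copy is induced.

Put $f(a_i)=a_i$. For every other vertex $x$ of $X$, put $f(x)=b_i$, where $i$ is least with $x\not\sim a_i$. Then $f$ fixes the copy and sends no edge onto a pair $\{a_i,b_i\}$. So $f$ is a simplicial retraction of $X$ onto the sphere. ∎

This completes the proof of Theorem 1.

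## 4. Closing the gap

So far we have used only that a new vertex creates no homology. We now show that it also kills, on average, a fraction of at least $(p/2)^{k+1}$ of the existing homology in degree $k$. We use half of its neighbours to choose a basis, and the other half to kill basis elements.

Two ingredients are borrowed. Lemma 5 is the acyclic carrier construction, familiar as "cones" in the theory of coboundary expansion [6, 12]. The passage from fields to $\mathbb Z$ by bounding the number of relevant primes follows Hoffman, Kahle and Paquette [8], with a determinant bound of the kind used by Kalai [9].

**Lemma 5.** *Let $k\ge0$ and let $B$ be a set of vertices of a complex $Y$. Suppose that $Y[B\cup\tau]$ is $(k-1)$-acyclic for every set $\tau$ of at most $k$ vertices. Then there are $k$-cycles $z_\sigma$ in $Y[B\cup\sigma]$, one for each $k$-face $\sigma$, which generate $H_k(Y)$.*

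*Proof.* Work in the augmented chain complex, with the faces oriented. For the faces $\tau$ of dimension $-1,0,\dots,k-1$ in turn, choose a chain $h(\tau)$ in $Y[B\cup\tau]$ with
$$\partial h(\tau)=\tau-h(\partial\tau),$$
and extend $h$ linearly. This is possible because the right side lies in $Y[B\cup\tau]$, has dimension at most $k-1$, and is a cycle: the previous stage gives $\partial h(\partial\tau)=\partial\tau$.

For a $k$-face $\sigma$, the chain $z_\sigma=\sigma-h(\partial\sigma)$ is likewise a cycle in $Y[B\cup\sigma]$. If $z=\sum c_\sigma\sigma$ is any $k$-cycle, then $\sum c_\sigma z_\sigma=z-h(\partial z)=z$. ∎

### Proof of Theorem 2

We prove by induction on $k\ge-1$ that there are $A>0$ and $0<c\le1$, depending only on $k$, such that for all $n\ge0$ and $0<p\le1$,
$$\mathbb P\big(X(n,p)\text{ is not }k\text{-acyclic}\big)\le(n+2)^A\exp(-c\,np^{k+1}).\tag{4}$$
Theorem 2 follows with $C_k=(A+1)/c$.

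For $k=-1$, (4) is trivial. Let $k\ge0$, and let $A,c$ be the constants for $k-1$. The cases $n\le2$ are absorbed by the new constants, so assume $n\ge3$. Put
$$s=\lfloor n/3\rfloor\ge n/5,\qquad\rho=(p/2)^{k+1}.$$

**Step 1: exposing the graph.** Let $X_m=X[\{1,\dots,m\}]$. At *step $m$* we join vertex $m+1$ to $B_m\cup D_m$, where $B_m$ and $D_m$ are new independent random subsets of $[m]$. They contain each element independently, with probabilities $p/2$ and $p/(2-p)\ge p/2$ respectively. The union contains each element with probability exactly $p$, so this generates $X(n,p)$. Let $\mathcal F_m$ be the history before step $m$. It determines $X_m$.

Call step $m$ *good* if $X_m[B_m\cup D_m]$ and all the complexes $X_m[B_m\cup\tau]$, for $\tau\subseteq[m]$ with $|\tau|\le k$, are $(k-1)$-acyclic.

There are at most $2(n+1)^k$ of these vertex sets. Each contains $B_m$ and is independent of $X_m$. By the induction hypothesis, each fails with probability at most
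$$(n+2)^A\,\mathbb E\,e^{-cp^k|B_m|}\le(n+2)^Ae^{-cmp^{k+1}/4}.$$
Here we used (2) with $x=1-e^{-cp^k}\ge cp^k/2$. Let $\mathcal G$ be the event that all steps $m$ with $n-2s\le m<n$ are good. Since $n-2s\ge s$,
$$\mathbb P(\mathcal G\text{ fails})\le2(n+2)^{A+k+1}e^{-csp^{k+1}/4}.\tag{5}$$

**Step 2: decay over a field.** Fix a field $F$ and put $\beta_m=\dim_F(H_k(X_m)\otimes F)$. This is at most the number of $k$-faces, so $\beta_m\le n^{k+1}$. We claim that
$$\mathbb E\big[\beta_{m+1}\mathbf 1_{\{\text{step }m\text{ is good}\}}\mid\mathcal F_m\big]\le(1-\rho)\beta_m.\tag{6}$$

Condition also on $B_m$. If some $X_m[B_m\cup\tau]$ with $|\tau|\le k$ is not $(k-1)$-acyclic, the indicator is zero. Otherwise Lemma 5 applies to $X_m$ and $B_m$. Choose $\beta_m$ faces $\sigma$ whose cycles $z_\sigma$ give a basis of $H_k(X_m)\otimes F$. Only now reveal $D_m$.

If the step is good, then $H_k(X_m)\to H_k(X_{m+1})$ is onto, by (1). If $\sigma\subseteq D_m$, then $z_\sigma$ lies in the neighbourhood of the new vertex, so it maps to zero. Hence, on a good step, $\beta_{m+1}$ is at most the number of chosen faces not contained in $D_m$. Each chosen face is contained in $D_m$ with probability at least $\rho$. This proves (6).

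Iterate (6) $s$ times and apply Markov's inequality. For $a\in\{n-2s,\,n-s\}$ and every field $F$, we obtain
$$\mathbb P\big(\mathcal G\text{ holds and }H_k(X_{a+s})\otimes F\neq0\mid\mathcal F_a\big)\le\eta,\qquad\text{where }\eta=n^{k+1}e^{-\rho s}.\tag{7}$$

**Step 3: integer coefficients.** Let $M=H_k(X_{n-s})$. By (7) with $a=n-2s$ and $F=\mathbb Q$, the probability that $\mathcal G$ holds and $M$ is infinite is at most $\eta$.

Now condition on $\mathcal F_{n-s}$, and suppose that $M$ is finite. Then $M$ lies in the torsion subgroup of the cokernel of the boundary matrix $\partial_{k+1}$ of $X_{n-s}$. Let $r\le n^{k+1}$ be the rank of this matrix. By the Smith normal form, the order of that torsion subgroup is the greatest common divisor of the $r\times r$ minors. Every column has $\ell^1$-norm $k+2$, so
$$|M|\le(k+2)^r\le2^{(k+1)n^{k+1}}.$$
Thus at most $(k+1)n^{k+1}$ primes divide $|M|$.

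On $\mathcal G$, the group $H_k(X_n)$ is a quotient of $M$. If it is nonzero, then $H_k(X_n)\otimes\mathbb F_\ell\ne0$ for one of these primes $\ell$. The primes are determined by $\mathcal F_{n-s}$, so we may apply (7) with $a=n-s$ to each of them. Altogether,
$$\mathbb P\big(H_k(X_n)\neq0\big)\le\mathbb P(\mathcal G\text{ fails})+\eta+(k+1)n^{k+1}\eta.$$

By (5), (7) and $s\ge n/5$, each term is at most a polynomial in $n$ times $\exp(-c'np^{k+1})$, where the polynomial and $c'>0$ depend only on $k$. The probability that $X_n$ is not $(k-1)$-acyclic has a bound of the same form, by induction and $p^k\ge p^{k+1}$. This proves (4). ∎

### Proof of Corollary 3

*Part 1.* Take $C\ge\max(C_k,4)$. Since $k\ge2$, we have $np^3\ge4\log n$, so w.h.p. $X$ is simply connected by Theorem 1(a). It is w.h.p. $k$-acyclic by Theorem 2, and hence $k$-connected by Hurewicz.

*Part 2.* W.h.p. the following three statements hold:

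* $X$ is $(k-1)$-connected, by part 1.
* $H_k(X)\neq0$, by Theorem 1(c).
* $H_j(X;R)=0$ for all $j>k$ and all $R$, by Section 3(b) applied with $k+1$.

In particular $H_{k+1}(X;\mathbb F_\ell)=0$ for every prime $\ell$. By universal coefficients, $H_k(X)$ is torsion-free, and hence free. By Hurewicz, a basis of $H_k(X)$ is represented by maps $S^k\to X$. Their wedge induces an isomorphism on all homology groups. Both spaces are simply connected CW complexes, so by Whitehead's theorem this map is a homotopy equivalence. ∎
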